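\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
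\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Schneider's conjecture for most primes]{$p$-adic heights, Frobenius structures and the Schneider conjecture for most primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elliptic Curves, $p$-adic Heights, Iwasawa Theory, Birch and Swinnerton-Dyer Conjecture}

\begin{abstract}
Consider a non-isotrivial one-parameter family of elliptic curves over $\QQ$ with any number of independent sections. We prove that on almost every rational fibre, the cyclotomic $p$-adic regulator of the sections is non-zero, and even of bounded valuation, for a set of primes $p$ of upper density close to one. On the fibres of analytic rank one, the $p$-adic $L$-function has a simple zero at these primes.

We derive this from a Diophantine theorem on differential equations with Frobenius structures: algebraic relations of bounded degree among $p$-adic periods can hold at a positive proportion of primes only on very few rational fibres.
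\end{abstract}
\maketitle

\section{Summary of Contents and Background}

This article has two parts. In the first we study the non-degeneracy of $p$-adic heights on elliptic curves as the prime $p$ tends to infinity, and we draw the consequences for $p$-adic $L$-functions and Beilinson--Kato classes. In the second we prove the general theorem on Frobenius matrices on which the first part rests.

\subsubsection*{\textbf{Part I. Schneider's conjecture for elliptic curves in families}}
Let $E/\QQ$ be an elliptic curve and $p$ a prime of good ordinary reduction. Let $\langle\,,\,\rangle_p$ be the cyclotomic $p$-adic height pairing on $E(\QQ)$ of \cite{Sch82,MT}.

\begin{conj}[Schneider]\label{conj:S}
The pairing $\langle\,,\,\rangle_p$ is non-degenerate on $E(\QQ)\otimes\QQ_p$.
\end{conj}

Hypotheses of this kind recur in B\"uy\"ukboduk's work \cite{Buy} on Perrin-Riou's conjecture. His comparisons with Heegner points, at non-split multiplicative primes and for CM abelian varieties, assume that a $p$-adic height is non-zero. Perrin-Riou's conjecture has since been proved by arguments that avoid the question \cite{BDV,BPS}, but Conjecture~\ref{conj:S} remains open. In analytic rank one it is equivalent to the assertion that the $p$-adic $L$-function $L_p(E,s)$ has a simple zero at $s=1$.

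Bertrand \cite{Bd} proved the conjecture for CM curves of rank one, and Burungale and Disegni \cite{BD} proved a generic version for anticyclotomic twists of CM abelian varieties. Wuthrich \cite{Wut} studied the regulator in a family of elliptic curves when $p$ is fixed. For a given curve of positive rank without CM, or of rank at least two, the published evidence known to us consists of computations made one prime at a time.

Let $\EE/\QQ(t)$ be an elliptic curve with non-constant $j$-invariant, and let $P_1,\dots,P_r\in\EE(\QQ(t))$ be independent points, with $r\ge1$. For $\theta\in\QQ$ outside a finite set, which we always discard, and for $p$ good and ordinary for the fibre $\EE_\theta$, put
$$R_p(\theta):=\det\big(\langle P_i(\theta),P_j(\theta)\rangle_p\big).$$

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $\EE$ and the $P_i$, with the following property. Let $H\ge3$ and $0<\eps<1$, and put $L=\eps^{-1}\log H$. Call a prime $p$ \emph{degenerate} for $\theta$ unless it is good and ordinary for $\EE_\theta$ and
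$$\ord_p R_p(\theta)\le CL^3 .$$
Fix a denominator $b\le H$ and consider the reduced fractions $\theta=a/b$ with $|a|\le H$.
\begin{itemize}
\item[(i)] For every sufficiently large $X$, at most $CL^C$ of them have more than $\eps\,\pi(X)$ degenerate primes up to $X$.
\item[(ii)] For all but at most $CL^C$ of them, the non-degenerate primes have upper density at least $1-\eps$. In particular, so do the primes with $R_p(\theta)\neq0$.
\end{itemize}
\end{thm}

For fixed $\eps$, only a power of $\log H$ of the integers $|\theta|\le H$ are exceptions to (ii). We may also take $\eps=H^{-\delta}$ with $\delta>0$ small. Then all but $O(H^{3/2})$ of the roughly $H^2$ rational numbers of height at most $H$ satisfy $R_p(\theta)\ne0$ for a set of primes of upper density at least $1-H^{-\delta}$.

When $\EE_\theta(\QQ)$ has rank $r$, the non-vanishing of $R_p(\theta)$ is Conjecture~\ref{conj:S}. The exceptional set is sparse enough to be avoided within the thin sets of fibres whose rank can be computed.

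\begin{cor}\label{cor:examples}
Let $r\in\{1,2\}$ and $\eps>0$. There are infinitely many non-CM elliptic curves over $\QQ$ of rank exactly $r$, with distinct $j$-invariants, each of which satisfies Conjecture~\ref{conj:S} for a set of primes of upper density at least $1-\eps$.
\end{cor}

Let $\gamma$ be a topological generator of the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ$, and let $\mathbb{BK}$ be the Beilinson--Kato class in $H^1_{\mathrm{Iw}}(\QQ,T_p(E))\otimes\QQ_p$.

\begin{cor}\label{cor:BSD}
Let $E=\EE_\theta$ be a non-exceptional fibre in Theorem~\ref{thm:main}(ii). The following hold for all $p$ in a set of upper density at least $1-\eps$.
\begin{itemize}
\item[(a)] If $L(E,s)$ has a simple zero at $s=1$, then so does $L_p(E,s)$.
\item[(b)] If $E(\QQ)$ has rank $r$ and $\Sha(E/\QQ)[p^\infty]$ is finite, then $L_p(E,s)$ vanishes to order exactly $r$ at $s=1$, and $\mathbb{BK}$ is divisible by $(\gamma-1)^{r-1}$ but not by $(\gamma-1)^r$.
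\end{itemize}
\end{cor}

In (a), the leading term is then the one predicted by Mazur, Tate and Teitelbaum, with the analytic order of $\Sha$; see \cite[Theorem A]{Dis}. The last assertion of (b) is the analogue in rank $r$ of Perrin-Riou's non-vanishing conjecture; compare \cite{BKS}.

\begin{rem}
These results fall short of Conjecture~\ref{conj:S}. The proof plays many fibres against one another, so it does not decide whether a given fibre is exceptional. It gives upper density rather than density because the exceptional fibres in Theorem~\ref{thm:main}(i) may depend on $X$.
\end{rem}

\subsubsection*{\textbf{Part II. Frobenius matrices at many primes}}
Consider a system $Y'=\Omega Y$ over $\QQ(t)$ whose differential Galois group $G$ is connected of dimension $d\geq1$, and which has a Frobenius structure $\Phi_p$ for almost all $p$. The precise hypotheses, \textbf{(H.Gal)} and \textbf{(H.Frob)}, are stated in \S\ref{sec:frobstr}. There we also define $e$-thin sets, which are subsets of hypersurfaces of degree at most $e$ in cosets of $G$. The matrix $\Phi_p(\theta,\theta)$ is the Frobenius of the fibre at $\theta$.

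\begin{thm}\label{thm:general}
Assume \textup{\textbf{(H.Gal)}} and \textup{\textbf{(H.Frob)}}, and let $e\ge1$. There is a constant $C$ with the following property. Let $h\ge1$ and $0<\eps<1$, and for each $p$ let $\Sigma_p$ be an $e$-thin set. Call $p$ \emph{special} for $\theta\in\QQ$ if $\Phi_p(\theta,\theta)$ is defined and
$$|\Phi_p(\theta,\theta)^{-1}-B|_p\le p^{-C(h/\eps)^3}\quad\text{for some }B\in\Sigma_p .$$
Then for every sufficiently large $X$, at most $C(h/\eps)^{3d+5}$ rational numbers of logarithmic height at most $h$ have $\eps\,\pi(X)$ or more special primes up to $X$.
\end{thm}

The hypersurfaces may vary arbitrarily with $p$.

\begin{rem}
The proof follows the pattern of a transcendence argument. We construct one polynomial which is small along the graph of Frobenius for all primes in a long interval. Its zeros are bounded by a Wronskian argument in the style of Siegel and Shidlovskii, and the denominators are controlled by Dwork's device of iterating Frobenius. The strategy of adding up congruences at many primes is not ours. It underlies the work of the Chudnovskys \cite{CC} and the recent determinant arguments of Matsusaka \cite{Mat} and Bachmann \cite{Bac} on finite zeta values and non-Wieferich primes. The tube $\TT_p$ below is the first $p$-jet space of Buium \cite{Bui}. The construction in \S\ref{sec:frob} is Kedlaya's algorithm \cite{Ked} carried out in a family, and bounds of the type obtained there appear in \cite{KT}.
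\end{rem}

\subsection{Notation}
We normalize $|p|_p=p^{-1}$. The norm of a matrix is the largest norm of an entry. We write $M^{\mathsf T}$ for the transpose of $M$ and $M^s=(M+M^{\mathsf T})/2$. The logarithmic height of a reduced fraction $a/b$ is $\log\max(|a|,b)$. The letter $C$ denotes constants which may change from line to line and never depend on $p$, $\theta$, $h$, $\eps$ or $X$.

\subsubsection{Frobenius structures}\label{sec:frobstr}
Let $\Delta\in\ZZ[t]$ be non-constant, and let $N$ be an even integer divisible by its leading coefficient. Put $\oo=\ZZ[1/N][t,1/\Delta]$. Let $\oo_n\subset\oo$ consist of the quotients $a/\Delta^n$ with $a\in\ZZ[1/N][t]$ of degree at most $(1+\deg\Delta)n$. These modules increase to $\oo$, have rank $O(n)$ and satisfy $\oo_n\oo_{n'}\subset\oo_{n+n'}$. For $p\nmid N$, consider the smooth connected affinoid
$$\TT_p:=\{(t,t')\in\CC_p^2:\ |t|_p\le1,\ |\Delta(t)|_p=1,\ |t'-t^p|_p\le p^{-1}\},$$
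with coordinates $t$ and $\tau=(t'-t^p)/p$. It contains $(\theta,\theta)$ whenever $\theta\in\ZZ_p$ and $\Delta(\theta)\in\ZZ_p^\times$. In that case we say that $p$ is \emph{regular} for $\theta$.

For $0<\kappa\le1$, let $\RR_{p,\kappa}$ be the ring of functions on $\TT_p$ of the form
$$\sum_{n,i\ge0}c_{n,i}\,a_{n,i}(t)\,\tau^i,\qquad c_{n,i}\in\QQ_p,\quad a_{n,i}\in\oo_n\otimes\ZZ_p,\quad \sup_{n,i}|c_{n,i}|_p\,p^{\kappa(n/p+i)}<\infty .$$
The infimum of this supremum over all representations is a complete, submultiplicative, ultrametric norm $\|\cdot\|$ which dominates the supremum norm.

Let $G\subset\mathrm{GL}_k$ be a connected algebraic group over $\QQ$ of dimension $d\geq1$, and let $\Omega\in M_k(\oo)$ take values in $\operatorname{Lie}G$. If $\Delta(\theta)\ne0$, let $Y_\theta(t)\in G(\QQ[[t-\theta]])$ be the solution of $Y'=\Omega Y$ with $Y_\theta(\theta)=1$. Our hypotheses are the following.

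\smallskip
\noindent\textbf{(H.Gal)} The differential Galois group of the system over $\CC(t)$ is $G$. Thus no non-zero element of $\CC[t]\otimes\CC[G]$ vanishes on the graph of $Y_\theta$.

\smallskip
\noindent\textbf{(H.Frob)} There are a number $\kappa$ and an integer $c\ge1$ such that for each $p\nmid N$ there is a matrix $\Phi_p\in M_k(\RR_{p,\kappa})$ with $\|\Phi_p\|\le p^c$, with $|\Phi_p^{-1}|_p\le p^c$ at every point of $\TT_p$, and with
\begin{equation}\label{eq:horizontal}
\partial_t\Phi_p(t,t')=\Omega(t)\,\Phi_p(t,t'),\qquad \partial_{t'}\Phi_p(t,t')=-\Phi_p(t,t')\,\Omega(t').
\end{equation}

If $p$ is regular for $\theta$, then \eqref{eq:horizontal} shows that near $(\theta,\theta)$ we have
\begin{equation}\label{eq:local}
\Phi_p(t,t')=Y_\theta(t)\,\Phi_p(\theta,\theta)\,Y_\theta(t')^{-1}.
\end{equation}

\begin{define}
A subset of $\mathrm{GL}_k(\QQ_p)$ is \emph{$e$-thin} if it lies in a coset $g_0G(\QQ_p)$ and in the zero set of a polynomial over $\QQ_p$, of degree at most $e$ in the matrix entries, which does not vanish identically on $g_0G$.
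\end{define}

\section{Part I. $p$-adic heights in families of elliptic curves}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:general}. Constants depend only on $\EE$ and the $P_i$. We enlarge $N$ finitely many times without comment.

\subsection{Preliminaries}
Replacing the $P_i$ by a common multiple changes $R_p$ by a fixed non-zero integer. We may therefore assume that they meet the identity component of every fibre of the N\'eron model over $\mathbb P^1_\QQ$. Fix an equation
$$y^2=f(t,x)=x^3+a_4(t)x+a_6(t),\qquad a_4,a_6\in\ZZ[t],$$
which, suitably homogenized, is minimal at every point of $\mathbb P^1_\QQ$. Put
$$Q_j=2P_j,\qquad D_i=(P_i)-(-P_i),\qquad D_j'=(Q_j)-(-Q_j),$$
and let $D=\{\pm P_i\}$ and $D'=\{\pm Q_j\}$. The $2r$ points $P_i,Q_j$ have distinct $x$-coordinates, because the $P_i$ are independent. For a prime $\ell$, let $i_\ell(D_i,D_j')_\theta\in\QQ$ be N\'eron's intersection pairing on $\EE_\theta$ at $\ell$.

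\begin{lemma}\label{lem:away}
There are an integer $N$, functions $\rho_{ij}\in\QQ(t)^\times$ and integers $n_{ij}$ such that for all reduced $\theta=a/b$ outside a finite set,
$$i_\ell(D_i,D_j')_\theta=\ord_\ell\big(\rho_{ij}(\theta)\,b^{n_{ij}}\big)\qquad(\ell\nmid N).$$
For any fixed $\ell$, the left side takes $O(h^3)$ values as $\theta$ runs over the numbers of logarithmic height at most $h$.
\end{lemma}

\begin{proof}
Let $\lambda_\ell$ be the N\'eron local height, normalized by $\ord_\ell$. The pairing equals $2\lambda_\ell(Q_j-P_i)-2\lambda_\ell(Q_j+P_i)$. Write one of the sections $R=Q_j\pm P_i$ as $(u/w^2,v/w^3)$, with integral binary forms $u,v,w$ such that $u$ and $w$ have no common zero. Since $R$ meets the identity components, $v$ and $3u^2+a_4w^4$ have no common zero either. Choose $N$ divisible by $6$ so that both statements remain true modulo every $\ell\nmid N$. For such $\ell$, the point $R(\theta)$ has non-singular reduction on the equation with coefficients $a_4(a,b)$ and $a_6(a,b)$. By \cite[Theorem VI.4.1]{Sil}, $\lambda_\ell(R(\theta))$ is $\ord_\ell w(a,b)$ plus a term independent of $R$. This proves the first assertion.

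For the second, pass to an extension of $\QQ_\ell$ of bounded degree over which the reduction is good or split multiplicative. The formulae of \cite[Theorems VI.4.1 and VI.4.2]{Sil} show that $\lambda_\ell(R(\theta))$ is a rational number of size $O(h)$. Its denominator divides a fixed multiple of $\max(1,-\ord_\ell j(\EE_\theta))$, which is $O(h)$.
\end{proof}

Choose $N$ and $\Delta$ so that the coordinates of the $P_i$ and $Q_j$ lie in $\oo$, and so that the following are units: the discriminant of $f$, the $y$-coordinates of these points, the differences of their $x$-coordinates, and the $\rho_{ij}$. Put $g(x)=\prod_i(x-x(P_i))$, and consider the module of odd functions $\cA=y^{-1}\oo[x,1/fg]$. Define
$$\HH:=\QQ\otimes\big(\cA\,dx\oplus\oo^r\big)\big/\big\{(d\varphi,(\varphi(Q_j))_j):\varphi\in\cA\big\},$$
where $d$ is taken along the fibres. This is the odd part of $H^1_{\mathrm{dR}}(\EE\smallsetminus D,D')$. Its Gauss--Manin connection is
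$$\nabla(u\,dx,(c_j))=\Big(\partial_tu\,dx,\ \big(\partial_tc_j-u(Q_j)\,\partial_tx(Q_j)\big)_j\Big).$$
Let $e_1,\dots,e_r$ be the standard basis of $\oo^r$. We identify a form $u\,dx$ with the pair $(u\,dx,0)$, and we put
$$\omega=\frac{dx}{y},\qquad\eta=\frac{x\,dx}{y},\qquad\nu_i=\frac{y(P_i)\,dx}{(x-x(P_i))\,y}.$$
The residue divisor of $\nu_i$ is $D_i$. We also write $\omega_1,\dots,\omega_{r+2}$ for these forms.

Let $w=\Delta^{a}fg$, where $a\geq1$ is such that $\Delta^{a-1}g\in\ZZ[1/N][t,x]$. Let $\cA_n$ consist of the functions $A/(yw^n)$ with $A\in\ZZ[1/N][t,x]$ of total degree at most $(1+\deg w)n$.

\begin{lemma}\label{lem:reduction}
Let $n\ge1$ and $u\in\cA_n$. There is a unique expression $u\,dx=d\varphi+\sum c_k\omega_k$ with $\varphi\in\QQ\otimes\cA$ and $c_k\in\QQ\otimes\oo$. Moreover $\delta\varphi\in\cA_{Cn}$ and $\delta c_k\in\oo_{Cn}$, where $\delta=\operatorname{lcm}(1,\dots,Cn)$.
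\end{lemma}

\begin{proof}
Uniqueness holds because the $\omega_k$ are independent in cohomology and no non-zero odd function is constant. For a polynomial $B$ in $x$ and $m\geq2$,
$$d\Big(\frac{B}{y(fg)^{m-1}}\Big)=\frac{B'fg-Bq_m}{y(fg)^m}\,dx,\qquad q_m=(m-\tfrac12)f'g+(m-1)fg'.$$
The discriminant of $fg$ is a unit. Hence there are fixed $u_1,u_2\in\oo[x]$ such that $u_1/(m-\frac12)+u_2/(m-1)$ inverts $q_m$ modulo $fg$ for every $m\ge2$. Using this inverse, we lower the exponent of $fg$ in the denominator by one, while raising the degrees in $x$, $t$ and $1/\Delta$ by $O(1)$. When the exponent is one, we remove the remaining finite poles by means of a form $d(B/y)$ and the $\nu_i$. We then lower the degree in $x$ by means of $d(x^iy)=((i+\frac32)x^{i+2}+\cdots)\,dx/y$. There are $O(n)$ steps in all, so $\varphi\in\QQ\otimes\cA_{Cn}$ and $c_k\in\QQ\otimes\oo_{Cn}$.

For the denominators, fix $\ell\nmid N$ and work over the discrete valuation ring $\ZZ[t]_{(\ell)}$. Over it $\EE$ has good reduction and $D\cup\EE[2]$ is \'etale. After an unramified extension, $u\,dx$ has an integral Laurent expansion at each point of this divisor, with a pole of order $O(n)$. The $\omega_k$ have at most simple poles, apart from a double pole at the origin. So the principal parts of $\delta\varphi$ are integral, except perhaps for the coefficient of the simple pole at the origin. If $\delta\varphi$ were not integral, a multiple of it would reduce modulo $\ell$ to a non-zero odd function with at most one simple pole. An elliptic curve has no such function. Thus $\delta\varphi$ is integral, and so are the $\delta c_k$, since the forms $\omega_k$ are linearly independent modulo $\ell$. We conclude by Gauss's lemma, as $w$ and $\Delta$ are primitive.
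\end{proof}

It follows that $(e_1,\dots,e_r;\omega,\eta;\nu_1,\dots,\nu_r)$ is a basis of $\HH$. Let $W_0$ be the span of the $e_j$, and let $W_1=W_0+\langle\omega,\eta\rangle$. These submodules are horizontal. The $e_j$ are horizontal, and so are the images of the $\nu_i$ in $\HH/W_1$. We write $Y'=\Omega_\HH Y$ for the equation satisfied by the coordinates of horizontal sections.

\subsection{Frobenius, uniformly in $p$}\label{sec:frob}

\begin{prop}\label{prop:frob}
For all sufficiently small $\kappa$ and all $p\nmid N$, there is a matrix $\Phi$ over $\RR_{p,\kappa}$ with $\|\Phi\|\le p^2$ which satisfies \eqref{eq:horizontal} for $\Omega_\HH$. If $p$ is regular for $\theta$, then $\Phi(\theta,\theta)$ is the matrix of the Frobenius of rigid cohomology on $\HH_\theta\otimes\QQ_p$.
\end{prop}

\begin{proof}
For a fixed $A\in\ZZ[1/N][t,x]$ we have
\begin{equation}\label{eq:fermat}
A(t',x^p)=A(t,x)^p+pA_1,
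\end{equation}
where $A_1\in\ZZ_p[t,x,\tau]$ has degree $O(p)$ in $t,x$ and degree $O(1)$ in $\tau$. Applying this to $\Delta$, we find for small $\kappa$ that
\begin{equation}\label{eq:norms}
\|a(t')\|\le p^{C\kappa n}\quad(a\in\oo_n),\qquad \|a(t')-a(t)^p\|\le p^{-1+C\kappa}\quad(a\in\oo\text{ fixed}).
\end{equation}

For $(t,t')\in\TT_p$, the formula
$$F(x,y)=\Big(x^p,\ y^p\big(f(t',x^p)/f(t,x)^p\big)^{1/2}\Big)$$
defines an overconvergent lift of Frobenius from $\EE_t$ to $\EE_{t'}$, away from the residue discs of $D\cup\EE[2]$. It sends $Q_j(t)$ into the residue disc of $Q_j(t')$. To a pair $(u\,dx,(c_j))$ on $\EE_{t'}$ we attach the primitives $\varphi_j$ of $u\,dx$ on these discs with $\varphi_j(Q_j(t'))=c_j$. Define
$$\Phi(u\,dx,(c_j))=\Big(F^*(u\,dx),\ \big(\varphi_j(F(Q_j(t)))\big)_j\Big).$$
The $\omega_k$ remain a basis of the odd overconvergent cohomology of each fibre, so this defines a linear map $\HH_{t'}\to\HH_t$. For $t=t'=\theta$ it is, by definition, the Frobenius of rigid cohomology.

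We have $\Phi e_j=e_j$. By \eqref{eq:fermat} and the binomial series, $F^*\omega_k=\sum_{i\ge0}p^iu_i\,dx$, where $u_i$ is a polynomial of degree at most $C(i+1)$ in $\tau$ with coefficients in $\cA_{Cp(i+1)}\otimes\ZZ_p$. Applying Lemma~\ref{lem:reduction} term by term gives $F^*\omega_k=d\psi_k+\sum_lM_{lk}\omega_l$, and hence
$$\Phi\omega_k=\sum_lM_{lk}\,\omega_l+\sum_j\Big(\int_{Q_j(t')}^{F(Q_j(t))}\omega_k-\psi_k(Q_j(t))\Big)e_j .$$
The $p$-part of $\operatorname{lcm}(1,\dots,n)$ is at most $n$. The $i$-th terms of $M_{lk}$ and $\psi_k(Q_j(t))$ therefore have norm at most
$$Cp\,(i+1)\,p^{-i+C\kappa(i+1)}.$$
If $C\kappa\le\frac12$ and $p$ is large, this is at most $p^2$ and tends to zero with $i$. Next write $\omega_k=u\,dx$ and $b_j=x(Q_j)$. The integral above equals
$$\sum_{n\ge1}\frac1n\cdot\frac{\partial_x^{n-1}u}{(n-1)!}(Q_j(t'))\cdot\big(b_j(t)^p-b_j(t')\big)^n .$$
The divided derivative lies in $\cA_{Cn}$. By \eqref{eq:norms} the $n$-th term has norm at most $np^{-n+C\kappa n}$. This proves the bound on $\Phi$.

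Finally, describe a local section of $\HH$ by the form $u\,dx$ together with its primitives $\varphi_j$. In this description $\nabla$ differentiates $u$ and the $\varphi_j$ with respect to the parameter, keeping $x$ fixed, and $\Phi$ substitutes $(t',x^p)$ for $(t,x)$. The result of the substitution is killed by $\partial_t$, and the substitution commutes with $\partial_{t'}$. The series above may be differentiated term by term, so these two facts give \eqref{eq:horizontal}.
\end{proof}

\subsection{Heights and Frobenius matrices}
The modules $\HH/W_0$ and $W_1$ are the odd parts of $H^1_{\mathrm{dR}}(\EE\smallsetminus D)$ and $H^1_{\mathrm{dR}}(\EE,D')$. Multiplication by $2$ identifies $H^1_{\mathrm{dR}}(\EE,D')$ with $H^1_{\mathrm{dR}}(\EE,D)$. Poincar\'e duality thus gives a perfect horizontal pairing
$$[\,,\,]:\HH/W_0\times W_1\longrightarrow\QQ\otimes\oo .$$
It vanishes on $W_1/W_0\times W_0$ and induces twice the cup product on $W_1/W_0$. Also $[\nu_i,e_j]$ is a non-zero constant times $\delta_{ij}$. We have $[\nu_i,\omega]=0$, since both classes lie in the first step of the Hodge filtration. On the fibres, Frobenius multiplies the pairing by $p$, by duality in rigid cohomology \cite{Ber}.

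Add to $\eta$ a combination of the $e_j$ so that $[\nu_i,\eta]=0$ for all $i$. Then rescale the $e_j$ by one rational number so that $[\nu_i,e_i]=-[\omega,\eta]$. We use this basis from now on. By \eqref{eq:norms}, we still have $\|\Phi\|\le p^C$.

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $U\in M_{2\times r}$, $S\in M_r$ and $A\in\mathrm{GL}_2$, put
$$\nn(U,S)=\begin{pmatrix}1_r&U^{\mathsf T}J&S\\0&1_2&U\\0&0&1_r\end{pmatrix},\qquad
\mm(A)=\begin{pmatrix}1_r&0&0\\0&A&0\\0&0&\det A\cdot1_r\end{pmatrix},\qquad\zz(S)=\nn(0,S).$$
The products $\nn(U,S)\mm(A)$ form a group $G^+$, with
\begin{gather*}
\nn(U_1,S_1)\,\nn(U_2,S_2)=\nn(U_1+U_2,\ S_1+S_2+U_1^{\mathsf T}JU_2),\\
\mm(A)\,\nn(U,S)\,\mm(A)^{-1}=\nn(AU/\det A,\ S/\det A).
\end{gather*}
Its elements are exactly the automorphisms which preserve $W_1$, fix $W_0$, act on $\HH/W_1$ by a scalar and multiply $[\,,\,]$ by the same scalar, namely $\det A$. Parallel transport therefore lies in the subgroup $\det A=1$, and $\Phi(\theta,\theta)$ lies in the coset $\det A=p$. For large $p$ there is a $\theta$ for which $p$ is regular. By \eqref{eq:local} and the identity theorem, $\Phi(t,t')$ lies in this coset at every point of $\TT_p$.

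Let $M=\nn(U,S)\mm(A)$ with $\det A=p$ and $\operatorname{tr}A\ne1+p$. Neither $1$ nor $p$ is an eigenvalue of $A$, so there are unique $M$-equivariant projections
$$\mathrm{pr}:\HH\to W_0,\qquad\Psi:\HH/W_0\to W_1/W_0 .$$
Let $\alpha$ be an eigenvalue of $A$ with $(A-\alpha)\omega\ne0$. Define scalars $\lambda_i$ and a matrix $\hh(M,\alpha)=(\hh_{ji})$ by
$$(A-\alpha)\big(\Psi(\nu_i)-\lambda_i\omega\big)=0,\qquad \mathrm{pr}(\nu_i-\lambda_i\omega)=\sum_j\hh_{ji}e_j .$$
Conjugating $M$ by $\zz(S_1)$ gives $\zz((1-p^{-1})S_1)M$. This replaces $\mathrm{pr}$ by $\mathrm{pr}\circ\zz(-S_1)$ and leaves the $\lambda_i$ unchanged. Hence
\begin{equation}\label{eq:shift}
\hh\big(\zz((1-p^{-1})S_1)M,\alpha\big)=\hh(M,\alpha)-S_1 .
\end{equation}

Now let $p$ be regular for $\theta$ and ordinary for $\EE_\theta$. Take $M=\Phi(\theta,\theta)$, and let $\alpha$ be the unit root. Then $\nu_i-\lambda_i\omega$ is the form of the third kind that Coleman and Gross \cite{CG} attach to $D_i$ and the unit root line; see \cite{Bes} for the description of their map $\Psi$ by means of Frobenius. Their global pairing is the canonical one \cite{Bes,BB}. Up to a normalizing constant in $\QQ^\times$, which is independent of $p$ and plays no role, we thus have
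\begin{equation}\label{eq:CG}
\langle P_i(\theta),P_j(\theta)\rangle_p=\int_{D_j'}(\nu_i-\lambda_i\omega)-\sum_{\ell\ne p}i_\ell(D_i,D_j')_\theta\,\log_p\ell ,
\end{equation}
where the integral is Coleman's. The map $(u\,dx,(c_j))\mapsto\big(c_j-\frac12\int_{D'_j}u\,dx\big)_j$ is a well defined projection onto $W_0$. It commutes with Frobenius by the change of variables formula, so it is $\mathrm{pr}$. Therefore $\hh_{ji}$ is $c_0$ times the integral in \eqref{eq:CG}, for a fixed $c_0\in\QQ^\times$.

We make two adjustments to the system. First, the group law shows that
$$\varpi:\ \nn(U,S)\mm(A)\longmapsto\nn\big(U,\ S^s+\tfrac12U^{\mathsf T}JU\big)\mm(A)$$
is an endomorphism of $G^+$. It multiplies $M$ by $\zz(S_1)$ for an alternating matrix $S_1$, so by \eqref{eq:shift} it preserves $\hh^s$. Let $G$ be the image under $\varpi$ of the subgroup $\det A=1$. This group is connected, of dimension $d=3+2r+r(r+1)/2$. The elements $\zz(S)$ with $S$ symmetric form a central subgroup $Z$, and $G/Z=M_{2\times r}\rtimes\mathrm{SL}_2$.

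Second, we absorb the functions $\rho_{ij}$. Put $\Lambda(t)=c_0\,(\log\rho_{ij}(t))^s$ and
$$\Omega:=d\varpi(\Omega_\HH)+d\zz(\Lambda'),\qquad\Phi_p(t,t'):=\zz\big(\Lambda(t)-p^{-1}\Lambda(t')\big)\,\varpi(\Phi(t,t')).$$
Here $\Lambda(t)-p^{-1}\Lambda(t')$ stands for $-c_0p^{-1}\big(\log(\rho_{ij}(t')/\rho_{ij}(t)^p)\big)^s$.

Define the \emph{type} of $\theta=a/b$ to be the datum of $b$ and of the numbers $i_\ell(D_i,D_j')_\theta$ for $\ell\mid N$. Take symmetric parts in \eqref{eq:CG}, and use Lemma~\ref{lem:away} and \eqref{eq:shift}. We obtain
\begin{equation}\label{eq:gram}
c_0\big(\langle P_i(\theta),P_j(\theta)\rangle_p\big)_{i,j}=\hh\big(\Phi_p(\theta,\theta),\alpha\big)^s-S_p ,
\end{equation}
where the symmetric matrix $S_p$ depends only on $p$ and the type of $\theta$.

\begin{prop}\label{prop:hyp}
The data $(G,\Omega,\Phi_p)$ satisfy \textup{\textbf{(H.Frob)}} and \textup{\textbf{(H.Gal)}}.
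\end{prop}

\begin{proof}
By \eqref{eq:norms} the logarithms above have norm at most $1$. The entries of $\varpi(\Phi)$ are fixed polynomials in $p^{-1}$ and the entries of $\Phi$. Hence $\|\Phi_p\|\le p^C$. Since $\det\Phi_p=p^{r+1}$, a bound of the same kind holds for the inverse. Locally $\Phi_p=\zz(\Lambda(t))\,\varpi(\Phi)\,\zz(-\Lambda(t'))$, so \eqref{eq:horizontal} follows from Proposition~\ref{prop:frob}.

The differential Galois group is a subgroup $G_1$ of $G$, and its image $\overline G_1$ in $G/Z$ is the Galois group of $\HH/W_0$. This image surjects onto $\mathrm{SL}_2$, because $j$ is not constant. Suppose that $\overline G_1\ne G/Z$. Then $\overline G_1\cap M_{2\times r}$ is a proper $\mathrm{SL}_2$-submodule, so all its elements kill some non-zero vector $(x_i)\in\CC^r$. The extension spanned by $W_1/W_0$ and $\sum x_i\nu_i$ then has Galois group $\mathrm{SL}_2$, so it splits. Its class in the Betti cohomology of the base, with coefficients in $H^1(\EE_t,\CC)$, is $\sum x_i\,\mathrm{cl}(2P_i)$. The classes $\mathrm{cl}(2P_i)$ are rational. They are linearly independent by Manin's theorem of the kernel \cite{Man}, according to which only torsion sections of a non-isotrivial elliptic curve have trivial class. This is a contradiction, so $\overline G_1=G/Z$.

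It follows that $G_1$ contains all the commutators $\zz(U_1^{\mathsf T}JU_2-U_2^{\mathsf T}JU_1)$. They include $\zz(2v^{\mathsf T}v)$ for every row vector $v$, and so they generate $Z$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (ii) follows from (i). Discard the finitely many $\theta$ for which $\EE_\theta$ has CM. For every other fibre the good ordinary primes have density one, by a theorem of Serre. Put $h=\log H$. By Lemma~\ref{lem:away}, the fractions under consideration have at most $Ch^C$ types. We may thus fix the type, and with it the matrices $S_p$.

The matrix $\Phi_p(\theta,\theta)$ lies in the coset $G(\QQ_p)\,\mm(\operatorname{diag}(p,1))$. Let $\Sigma_p$ be the set of inverses of those $M$ in this coset for which, for some eigenvalue $\alpha$, the matrix $\hh(M,\alpha)$ is defined and $\det(\hh(M,\alpha)^s-S_p)=0$.

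We check that $\Sigma_p$ is $e$-thin, with $e$ depending only on $r$. Put $q=A_{21}(1+p-\operatorname{tr}A)$. The definition of $\hh$ involves only the inverses of $A-1$ and $A-p$, and a division by $A_{21}$. So there is an absolute constant $a$ such that, where $q\ne0$, the entries of $q^a\hh(M,\alpha)$ are polynomials of bounded degree in $\alpha$ and the entries of $M$. The product over the two eigenvalues
$$Q(M)=q\prod_\alpha\det\big(q^a(\hh(M,\alpha)^s-S_p)\big)$$
is then a polynomial of bounded degree in the entries of $M$, and hence in those of $M^{-1}$, as $\det M$ is constant on the coset. It vanishes whenever $M^{-1}\in\Sigma_p$. It is not identically zero on the coset: if $q\ne0$, then \eqref{eq:shift} shows that $Q(\zz(s\cdot1_r)M)$ has degree $2r$ in $s$.

Let $p$ be a large prime which is regular for $\theta$ and ordinary for $\EE_\theta$, and suppose that $\ord_pR_p(\theta)\ge r(K+c+1)$ for an integer $K$. As $p$ is odd, the symmetric matrix \eqref{eq:gram} can be diagonalized by a change of basis in $\mathrm{GL}_r(\ZZ_p)$. One diagonal entry has valuation at least $K+c+1$. So the matrix becomes singular after subtracting a symmetric $S_1$ with $|S_1|_p\le p^{-K-c-1}$. By \eqref{eq:shift},
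$$B=\Phi_p(\theta,\theta)^{-1}\,\zz\big(-(1-p^{-1})S_1\big)$$
lies in $\Sigma_p$, and $|\Phi_p(\theta,\theta)^{-1}-B|_p\le p^{-K}$.

Apply Theorem~\ref{thm:general} with $\eps/2$ in place of $\eps$, as Proposition~\ref{prop:hyp} allows. If the constant in Theorem~\ref{thm:main} is large enough, we have just seen that all degenerate primes for $\theta$, outside a set of density zero, are special. Thus for large $X$, a fraction with more than $\eps\pi(X)$ degenerate primes up to $X$ has at least $\frac\eps2\pi(X)$ special ones. There are at most $CL^{3d+5}$ such fractions of each type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For $r=2$ we use Zywina's family
$$y^2=x^3-5(t+16)x^2+4(t+16)(t+25)x,$$
with the independent points $(t+16,6(t+16))$ and $(36,12(t-2))$. Its fibre at $m/n^2$ has rank $2$ whenever $m$, $m+16n^2$ and $m+25n^2$ are primes congruent to $11$ modulo $24$; see \cite[Theorem 1.2 and \S1.1]{Zyw}.

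For $r=1$ we use $y^2=x(x-t)(x+t+2)$ and $P=(-t,2t)$. At $t=2$ we have $x(2P)=9/4$, so $P$ has infinite order. Suppose that $p_1=m$, $p_2=m+n^2$ and $p_3=m+2n^2$ are primes congruent to $3$ modulo $8$. The fibre at $m/n^2$ is $y^2=x(x^2+2n^2x-p_1p_3)$. We descend by the isogeny whose kernel is generated by $(0,0)$. One Selmer group lies in the group generated by $-1,p_1,p_3$. The other consists of the squarefree $\delta\mid2p_2$ for which
$$\delta w^2=(\delta u^2-2n^2v^2)^2+4p_1p_3v^4$$
is everywhere locally soluble with $(u,v)\neq(0,0)$. Such a $\delta$ is positive. It is also a square modulo $p_1$ and modulo $p_3$, because for coprime $u,v$ the right side is, at each of these primes, either a unit square or of valuation one. Now $2$ and $2p_2$ are non-squares modulo $p_1$, and $p_2\equiv-n^2$ is a non-square modulo $p_3$. So $\delta=1$. The product of the orders of the two Selmer groups is at most $8$. Hence the $2^\infty$-Selmer corank, and with it the rank, is at most $1$.

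In either family, call a coprime pair $(m,n)$ bad if the primes with $R_p(m/n^2)\ne0$ have upper density less than $1-\eps$. By Theorem~\ref{thm:main}, there are $O_\eps(H^{1/2}(\log H)^C)$ bad pairs for which the largest of the three numbers above is at most $H$. Remove all these largest numbers from the set of primes in the relevant residue class. What remains has positive relative density in the primes. By the theorem of Tao and Ziegler \cite[Theorem 1.3]{TZ}, such a set contains infinitely many progressions $m,\ m+k_1n^2,\ m+k_2n^2$ with $n>0$, for any given integers $k_1,k_2$. The resulting pairs are coprime and not bad, and the corresponding fibres have rank exactly $r$. They have infinitely many $j$-invariants, of which only finitely many are CM.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BSD}]
Let $p>3$ be a prime with $R_p(\theta)\ne0$, large enough for $E[p]$ to be irreducible. In case (a) the rank is one, by Gross--Zagier and Kolyvagin, so $r=1$. By Perrin-Riou's formula \cite{PR87}, in the form \cite[Theorem A]{Dis}, we have $L_p(E,1)=0$, and $L_p'(E,1)$ is a non-zero multiple of $R_p(\theta)$.

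In case (b), the characteristic power series of the dual Selmer group over the cyclotomic $\ZZ_p$-extension vanishes to order exactly $r$ at the trivial character, by the theorem of Schneider and Perrin-Riou \cite{Sch85,PR92}. Up to a power of $p$, this series generates the same ideal as $L_p$ \cite{BCS}. This gives the first assertion. As $r$ is also the Selmer corank over $\QQ$, the localization of the dual Selmer group at $(\gamma-1)$ is semisimple. So is the localization of its quotient, the dual fine Selmer group. The length of the latter is therefore the corank of the fine Selmer group over $\QQ$, which is $r-1$. The second assertion now follows from Kato's equivalent form of the main conjecture \cite[\S17.13]{Kat}, as in \cite{Buy} when $r=1$.
\end{proof}

\begin{rem}
The curves of rank one in the proof of Corollary~\ref{cor:examples} have rational $2$-torsion and $2^\infty$-Selmer corank one. Granting the $2$-converse theorem of the preprint \cite{OAI}, they have analytic rank one, and Corollary~\ref{cor:BSD}(a) applies to them. We make no other use of that preprint.
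\end{rem}

\section{Part II. Frobenius matrices at many primes}

In this section we prove Theorem~\ref{thm:general}. Constants $C$ depend only on $G,\Omega,N,\Delta,\kappa,c$ and $e$.

\subsection{The set up}
We begin with two consequences of the definitions in \S\ref{sec:frobstr}.

\begin{lemma}\label{lem:count}
Let $K\ge1$ be an integer. The elements of $\RR_{p,\kappa}$ of norm at most $p^K$ fall into at most $p^{CpK^3}$ classes modulo the functions bounded by $p^{-K}$ on $\TT_p$.
\end{lemma}

\begin{proof}
Choose a representation in which the defining supremum is at most $p^{K+1}$. The terms with $\kappa(n/p+i)>2K+1$ are bounded by $p^{-K}$. The sum of the others lies in $p^{-K-1}M$, where $M$ is a fixed free $\ZZ_p$-module of rank $O(pK^2)$ whose elements are bounded by $1$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\ell\nmid N$ be regular for $\theta$, and let $j\ge0$. Then $Y_\theta$ converges on the disc $|t-\theta|_\ell\le\ell^{-1/\ell^j}$ and is bounded there by $\ell^{2cj}$. On the disc with $j=1$, the point $(t,\theta)$ lies in $\TT_\ell$ and
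\begin{equation}\label{eq:leaf}
Y_\theta(t)=\Phi_\ell(t,\theta)\,\Phi_\ell(\theta,\theta)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
All derivatives of $Y_\theta$ at $\theta$ are $\ell$-integral and $\ell$ is odd, which settles the case $j=0$. For $|t-\theta|_\ell<1$ we have $|t^\ell-\theta|_\ell\le\max(\ell^{-1},|t-\theta|_\ell^\ell)$, since $\theta^\ell\equiv\theta$ modulo $\ell$. By \eqref{eq:local},
$$Y_\theta(t)=\Phi_\ell(t,t^\ell)\,Y_\theta(t^\ell)\,\Phi_\ell(\theta,\theta)^{-1},$$
and the first assertion follows by induction on $j$. The second follows from the same inequality and \eqref{eq:local}.
\end{proof}

Let $R(m)$ be the dimension of the space $V_m$ of functions on $G$ given by polynomials over $\QQ$ of degree at most $m$ in the matrix entries $v=(v_{ij})$. For large $m$ it is a polynomial in $m$ of degree $d$. Hence for $m\ge1$,
$$C^{-1}m^d\le R(m)\le Cm^d,\qquad R(m)-R(m-e)\le Cm^{d-1}.$$
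As $G$ is geometrically irreducible, multiplication by a polynomial which is non-zero on a coset of $G$ is injective on the functions on that coset. So the polynomials of degree at most $m$ span a space of functions of dimension at most $Cm^{d-1}$ on any $e$-thin set.

Let $C_1\ge4$ be a large constant, to be chosen at the end. The constants $C$ below do not depend on it. Put
$$L=\lceil C_1h/\eps\rceil,\qquad m=L^3 .$$
We take the constant in the theorem so large that every special prime satisfies
\begin{equation}\label{eq:close}
|\Phi_p(\theta,\theta)^{-1}-B|_p\le p^{-(2c+1)m}\quad\text{for some }B\in\Sigma_p .
\end{equation}
Let $X$ be a large integer. In what follows, $O(1)$ and $o(X)$ refer to $X\to\infty$ with $h$ and $L$ fixed. Let $\Theta$ be the set of rational numbers of logarithmic height at most $h$ which have at least $\eps\pi(X)$ special primes up to $X$. We shall derive a contradiction from the assumption
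\begin{equation}\label{eq:many}
|\Theta|\ge L^2+L^5R(m).
\end{equation}
The right side is at most $CL^{3d+5}$, so this will prove the theorem.

\subsection{The auxiliary polynomial}
Fix a set of monomials of degree at most $m$ which form a basis of $V_m$. Consider the polynomials $F(t,t',v)$ with integer coefficients which have degree less than $XL^2$ in $t$ and less than $L^2$ in $t'$, and which involve only these monomials in $v$. They form a lattice of rank $XL^4R(m)$.

\begin{prop}\label{prop:aux}
There is a non-zero $F$ in this lattice, with coefficients of size at most $\exp(CXL^2)$, such that
\begin{equation}\label{eq:small}
\big|F\big(t,t',\Phi_p(t,t')B\big)\big|_p\le p^{-m}\quad\text{on }\TT_p
\end{equation}
for every prime $p\in(X/L,X]$ and every $B\in\Sigma_p$ with $|B|_p\le p^c$.
\end{prop}

\begin{proof}
Fix $p$. The function in \eqref{eq:small} depends linearly on the vector formed by the values at $B$ of all monomials of degree at most $m$. As $B$ varies, these vectors generate a bounded $\ZZ_p$-module of rank at most $Cm^{d-1}$, because $\Sigma_p$ is thin. By Nakayama's lemma, at most $Cm^{d-1}$ of them generate it. It suffices to impose \eqref{eq:small} for the corresponding matrices $B$.

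For $a<XL^2$ we have $\|t^a\|\le p^{a/p}\le p^m$. Also $\|t'\|\le p$ and $\|\Phi_pB\|\le p^{2c}$. So the function in \eqref{eq:small} has norm at most $p^{(2c+2)m}$. By Lemma~\ref{lem:count}, each pair $(p,B)$ cuts out a sublattice of index at most $p^{Cpm^3}$. The index $I$ of the intersection of these sublattices satisfies
$$\log I\le Cm^{d+2}\sum_{p\le X}p\log p\le CX^2m^{d+2}.$$
By the pigeonhole principle, the intersection contains a non-zero $F$ whose coefficients have logarithmic size at most
$$\frac{\log I}{XL^4R(m)}\le\frac{CXm^2}{L^4}=CXL^2.\qedhere$$
\end{proof}

\subsection{A zero estimate}
For $\theta\in\Theta$ put
$$f_\theta(t):=F\big(t,\theta,Y_\theta(t)\big)\in\QQ[[t-\theta]].$$

\begin{prop}\label{prop:zero}
For some $\theta\in\Theta$, the series $f_\theta$ is non-zero and vanishes at $\theta$ to order $T\le X/L+O(1)$.
\end{prop}

\begin{proof}
By \textbf{(H.Gal)}, we have $f_\theta=0$ only if $F(t,\theta,v)=0$. This happens for fewer than $L^2$ values of $\theta$.

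Let $V$ be the tensor product of $V_m$ with the space of polynomials of degree less than $L^2$ in $t'$, so that $F\in V\otimes\QQ[t]$. Since $\Omega$ takes values in $\operatorname{Lie}G$, the operator
$$\partial=\frac{\partial}{\partial t}+\sum_{i,j}(\Omega v)_{ij}\frac{\partial}{\partial v_{ij}}$$
is a connection on $V\otimes\QQ(t)$, with no singularity at any $\theta\in\Theta$. Let $W$ be the $\QQ(t)$-span of the $\partial^iF$, and let $\rho\le L^2R(m)$ be its dimension. The Wronskian
$$w=F\wedge\partial F\wedge\cdots\wedge\partial^{\rho-1}F$$
is non-zero. Multiplied by a power of $\Delta$ with exponent $O(1)$, its coordinates become polynomials of degree at most $\rho XL^2+O(1)$.

Fix $\theta$ with $f_\theta\ne0$. The module $V\otimes\QQ[[t-\theta]]$ has a horizontal basis. As $W$ is stable under $\partial$, we may choose this basis so that its first $\rho$ elements $\xi_1,\dots,\xi_\rho$ span $W\otimes\QQ((t-\theta))$. Write $F=\sum_{i\le\rho}g_i\xi_i$ with $g_i\in\QQ[[t-\theta]]$. Then
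$$w=\operatorname{Wr}(g_1,\dots,g_\rho)\,\xi_1\wedge\cdots\wedge\xi_\rho .$$
The substitution $t'=\theta$, $v=Y_\theta(t)$ turns $\partial$ into $d/dt$, so it sends the $\xi_i$ to constants. Hence $f_\theta$ is a non-trivial linear combination of the $g_i$ with constant coefficients. It follows that every coordinate of $w$ vanishes at $\theta$ to order at least $\ord_\theta f_\theta-\rho$. Counting the zeros of one non-zero coordinate gives
$$\sum_{\theta\in\Theta,\ f_\theta\ne0}(\ord_\theta f_\theta-\rho)\le XL^4R(m)+O(1).$$
By \eqref{eq:many} the sum has at least $L^5R(m)$ terms, and the proposition follows.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $\theta$ and $T$ as in Proposition~\ref{prop:zero}, and let $\beta\in\QQ^\times$ be the coefficient of $(t-\theta)^T$ in $f_\theta$. We bound $\beta$ at every place.

\emph{Special primes.} Let $p\in(X/L,X]$ be special for $\theta$, and take $B$ as in \eqref{eq:close}. Then $|B|_p\le p^c$. By \eqref{eq:leaf} and \eqref{eq:close}, the function $f_\theta(t)$ differs from $F(t,\theta,\Phi_p(t,\theta)B)$ by at most $p^{-m}$ on the disc $|t-\theta|_p\le p^{-1/p}$. By \eqref{eq:small}, $f_\theta$ is thus bounded by $p^{-m}$ on this disc. Cauchy's inequality gives
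$$|\beta|_p\le p^{-m+T/p}\le p^{2-m}.$$
There are at least $\eps\pi(X)-\pi(X/L)$ such primes, and $L\ge4/\eps$. For large $X$, the prime number theorem shows that the sum of their logarithms is at least $\eps X/2$. Their total contribution to $\sum_v\log|\beta|_v$ is therefore at most $-\eps mX/4$.

\emph{Other regular primes.} Let $\ell\nmid N$ be regular for $\theta$. If $\ell>T$, then $\beta$ is $\ell$-integral. If $\ell\le T$, apply Lemma~\ref{lem:growth} with $j=\lceil\log T/\log\ell\rceil$. It gives $|\beta|_\ell\le\ell^{2cmj+1}$, so that $\log|\beta|_\ell\le Cm\log T$. Since $\pi(T)\log T\le CT$, these primes contribute at most $CmT\le CXL^2+O(1)$.

\emph{The remaining primes.} These divide $N$, the denominator of $\theta$ or the numerator of $\Delta(\theta)$, so the sum of their logarithms is at most $Ch$. We have $T!\,\beta=(\partial^TF)(\theta,\theta,1)$. For a fixed integer $a$, the polynomial $(N\Delta)^{aT}\partial^TF$ has integer coefficients, and its total degree in $t$ and $t'$ is at most $CXL^2$. Also $\ord_\ell T!\le T$. These primes therefore contribute at most $CXL^2h$.

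\emph{The archimedean place.} We have $|\theta|\le e^h$ and $|\Delta(\theta)|\ge e^{-Ch}$. So $Y_\theta$ is holomorphic and bounded by $2$ on a disc of radius $e^{-Ch}$ about $\theta$. By Proposition~\ref{prop:aux} and Cauchy's inequality, $\log|\beta|\le CXL^2h+o(X)$.

Adding the four contributions, the product formula gives
$$0\le-\tfrac14\eps L^3X+CXL^2h+o(X).$$
For large $X$ this forces $L\le Ch/\eps$, with $C$ independent of $C_1$. That is false once $C_1$ is large enough. Hence \eqref{eq:many} fails for all large $X$.
\end{proof}

\end{document}
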